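\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{Div}

\title{Nearly Tight Bounds for Learning Polyhedra\\ with or without a Margin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
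We show that an intersection of $k$ arbitrary halfspaces can be PAC learned under any distribution on $B$-bit points of $\R^n$ in time $k^{\sqrt n\,\polylog(nB)}\poly(1/\eps)$. No margin is assumed. For real inputs with margin $\rho$, this gives the exponent $\sqrt n\log k\cdot\polylog(n\log(1/\rho))$, an exponential improvement in the dependence on $\rho$ over the exponent $\sqrt{n\log k\log(1/\rho)}$ of Patel and Vempala. We also prove a statistical query lower bound with exponent $\Omega(\sqrt{n\log k\log m})$, where $m=\min\{k,1/\rho\}$, whenever $m\ge n^4$ and $k\le m^n$. It matches their exponent up to a constant when $1/\rho\le k$, and ours up to the polylogarithmic factor when $1/\rho\ge k$.
\end{abstract}

\section{Introduction}

A polyhedron with $k$ facets labels a point $x\in\R^n$ by
\[
f(x)=\begin{cases}+1&\text{if } w_i\cdot x>b_i\text{ for every }i\in[k],\\ -1&\text{otherwise.}\end{cases}
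\]
For $k=1$, linear programming learns $f$ under every distribution, however close the examples come to the boundary. For larger $k$, most algorithms need a margin $\rho$, and their running time deteriorates quickly as $\rho$ shrinks. The bounds obtained from random projection and polynomial approximation are exponential in $k$ or in a power of $1/\rho$ \cite{AV,KS,GK}. Patel and Vempala \cite{PV} avoided both dependences, with running time
\begin{equation}\label{eq:pv}
2^{O(\sqrt{n\log k\log(1/\rho)})}\cdot\poly(k,1/\rho,1/\eps).
\end{equation}
This is $2^{\tO(\sqrt n)}$ when $k$ and $1/\rho$ are polynomial in $n$. However, points with $\poly(n)$ bits, and even points of the Boolean cube, can have margin $2^{-n}$. Then \eqref{eq:pv} is exponential in the dimension.

Some recent algorithms do without a margin by restricting $k$. Alman, Patel and Servedio \cite{APS} learn any function of $k$ halfspaces over $\R^n$ in time $2^{\sqrt n(\log n)^{O(k)}}$, and Lu \cite{Lu} learns an intersection of two halfspaces over rational points in time $2^{O(\sqrt n)}$. Over the cube, Esfandiari and Hajiaghayi \cite{EH} learn intersections of $n^{2-\Omega(1)}$ halfspaces, even agnostically, in time $2^{O(n/\log\log n)}$.

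\paragraph{Lower bounds.}
Klivans and Sherstov \cite{KSh} proved that statistical query (SQ) algorithms need time $2^{\Omega(\sqrt n)}$ to learn an intersection of $\sqrt n$ halfspaces. Tiegel \cite{Tie} gave stronger SQ and lattice-based bounds for small $k$. These results explain the factor $\sqrt n$ in \eqref{eq:pv}. They do not determine how the exponent should grow with $k$ and $1/\rho$.

\paragraph{Our work.}
We show that the margin stops mattering, up to factors polynomial in $\log n$ and $\log\log(1/\rho)$, once it falls below $1/k$. In particular, polyhedra with $\poly(n)$ facets can be learned in time $2^{\tO(\sqrt n)}$ from examples with $\poly(n)$ bits, with no further assumption. We also show that for margins between $1/k$ and $n^{-4}$, no SQ algorithm improves the exponent in \eqref{eq:pv} by more than a constant factor.

\subsection{Results}

Our main theorem is the following. Throughout, $k\ge2$.

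\begin{theorem}\label{thm:main}
Let $\calD$ be any distribution on points of $\R^n$ whose coordinates are $B$-bit rationals, and let $f$ be an intersection of $k$ halfspaces with arbitrary real coefficients. Then $f$ can be $(\eps,\delta)$-PAC learned in time
\[
k^{\sqrt n\,\log^{O(1)}(nB)}\cdot\poly(1/\eps,\log(1/\delta)).
\]
\end{theorem}

Over the cube this is $k^{\tO(\sqrt n)}$, with no dependence on the weights. Rounding the examples gives the following bound in the setting of \cite{PV}.

\begin{corollary}\label{cor:margin}
If $\calD$ has margin $\rho$ with respect to $f$ (Definition~\ref{def:margin}), then $f$ can be $(\eps,\delta)$-PAC learned in time
\[
k^{\sqrt n\,\log^{O(1)}(n\log(1/\rho))}\cdot\poly(1/\eps,\log(1/\delta)).
\]
\end{corollary}

For $k=\poly(n)$, the bound \eqref{eq:pv} is $2^{\tO(\sqrt n)}$ as long as $\rho\ge2^{-\polylog(n)}$. Corollary~\ref{cor:margin} extends this to $\rho\ge2^{-2^{\polylog(n)}}$. The same gain holds for soft margins.

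\begin{theorem}\label{thm:soft}
If $\calD$ has $\rho$-soft margin $s$ with respect to $f$, then $f$ can be learned to error $s+\eps$, with probability $1-\delta$, in time $(k/\eps)^{\sqrt n\,\log^{O(1)}(n\log(1/\rho))}\poly(\log(1/\delta))$.
\end{theorem}

Finally, we prove a lower bound in all three parameters.

\begin{theorem}\label{thm:sq}
Let $n$ be sufficiently large, let $m=\min\{k,1/\rho\}$, and suppose that $m\ge n^4$ and $k\le m^n$. Any SQ algorithm that learns intersections of $k$ halfspaces with margin $\rho$ in $\R^n$ to error $1/3$ makes $2^{\Omega(\sqrt{n\log k\log m})}$ queries, or a query of tolerance $2^{-\Omega(\sqrt{n\log k\log m})}$.
\end{theorem}

When $1/\rho\le k$, this is the exponent of \eqref{eq:pv}. When $1/\rho\ge k$, the bound is $k^{\Omega(\sqrt n)}$, and it holds for examples with $O(\log k)$-bit coordinates. Thus the smaller of the exponents in \eqref{eq:pv} and Corollary~\ref{cor:margin} matches Theorem~\ref{thm:sq} over its whole range, up to a factor $\polylog(n\log(1/\rho))$.

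We have not optimized this factor, whose degree is large. Our hypotheses are not intersections of halfspaces, and we do not claim that our learner is an SQ algorithm. We also do not obtain time $k^{O(\sqrt n)}$ for real inputs of unbounded precision.

\subsection{Technical Overview}

\subsubsection{Overview of Theorem~\ref{thm:main}}

Fix a facet $w$ that is violated by a $1/k$ fraction of the negative examples. In homogeneous coordinates, $w\cdot x\ge1$ on all positives and $w\cdot x\le0$ on these negatives. It suffices to find a region of mass $2^{-\tO(\sqrt n)}$ that favors these negatives over the positives by a factor $1+1/\polylog$. Repeating this $\tO(\log k)$ times gives a weak learner.

If a noticeable fraction of the positives have $w\cdot x$ comparable to its maximum, then a Gaussian reweighting finds such a region, much as in \cite{Rot,APS,Lu}. The difficulty is that the values $w\cdot x$ may be spread over $\poly(nB)$ scales, with few points at each. We can afford to guess $\tO(\sqrt n)$ bits once, but not at every scale.

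We therefore descend through the scales with a \emph{list} of large sets of positives, on one of which $w$ is small. At each scale we expand the list by guessing and then prune it. The heart of the proof is that the pruned list has size $2^{\tO(\sqrt n)}$, however many scales we have passed. This takes three steps.

First, we partition the positives into cells that satisfy a Poincar\'e inequality for quadratic polynomials. After restricting to a part of the sample, the set where $w\cdot x$ is large has low density in most cells. We call such a set \emph{sparse}. Deleting a sparse set affects the covariance substantially in only $\tO(\sqrt n)$ directions.

Second, a nonnegative linear function whose large values lie on a sparse set is skewed, so third moments reveal it. We use this to guess the function at a cost proportional to a suitable measure of the set where it is largest.

Third, we compare candidate functions with one another. If one candidate is large on the set where another is small, we pay to describe where this happens. Successive payments are charged to disjoint parts of a single sparse set, so they total $\tO(\sqrt n)$.

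Several ingredients come from elsewhere. We remove outliers as in Dunagan and Vempala \cite{DV}. The first step is in the spirit of correlation rounding \cite{BRS}, entropy-efficient decompositions \cite{Eld} and the reweighting argument of \cite{BKS}. Random contractions of third moments are standard in tensor decomposition \cite{MSS}. Lemma~\ref{lem:far} uses the halfspace containers of \cite{BKMS}, and Theorem~\ref{thm:soft} uses the covering argument of \cite{PV}.

\subsubsection{Overview of Theorem~\ref{thm:sq}}

As in \cite{Tie} and the appendix of \cite{PV}, one halfspace over quadratic monomials can exclude one value of an inner product. We replace parities by inner products modulo a large number $q$, which uses up the margin. We then split the coordinates into blocks, which trades dimension for facets.

\section{Preliminaries}

\textbf{Notation.}
We append a coordinate equal to $1$ and clear denominators. After renaming $n$ and $B$, the examples lie in $\calX=\{x\in\mathbb Z^n\setminus\{0\}:\|x\|\le2^B\}$ and all halfspaces pass through the origin. Let $L=\ln(nB)$. By increasing $B$, we assume that $L$ exceeds a large absolute constant. From now on $\poly$ means $(nB)^{O(1)}$, and $\tO(a)$ means $aL^{O(1)}$.

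Sets of examples are multisets, which we identify with their uniform distributions. We write $\nu(\phi)$ for the integral of $\phi$ against $\nu$. Inverses of singular matrices are taken on their ranges. To \emph{guess} an object is to choose it at random, and all stated success probabilities are lower bounds. We count real arithmetic operations, and treat Gaussian sampling, eigendecomposition and convex programming as exact polynomial-time primitives.

\subsection{PAC Learning}

An $(\eps,\delta)$-PAC learner receives independent examples $(x,f(x))$ with $x\sim\calD$. With probability $1-\delta$ it must return a hypothesis of error at most $\eps$. We use two classical results.

\begin{theorem}[\cite{Sch,Fre}]\label{thm:boost}
Suppose that under every distribution, an algorithm running in time $T$ finds a hypothesis of error at most $1/2-\beta$ with probability $3/4$. Then there is an $(\eps,\delta)$-PAC learner running in time $\poly(T,1/\beta,1/\eps,\log(1/\delta))$.
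\end{theorem}

\begin{theorem}[Uniform convergence; see \cite{BEHW}]\label{thm:vc}
With probability $0.99$, a sample of size $(d/\beta)^{O(1)}$ estimates the masses of all sets in a class of VC dimension $d$ to within $\beta$.
\end{theorem}

A \emph{region} is a subset of $\R^n$ defined by a Boolean formula of size $\poly$ whose atoms are quadratic inequalities. By Sauer's lemma, regions have VC dimension $\poly$.

\subsection{Halfspaces}

\begin{definition}[Margin and soft margin]\label{def:margin}
Let $\calD$ be supported on the unit ball, and let $\|w_i\|=1$. We say that $\calD$ has \emph{margin} $\rho$ if $\min_i(w_i\cdot x-b_i)\le-\rho$ for every negative $x$ in its support. Its \emph{$\rho$-soft margin} is $\Pr_{x\sim\calD}[\min_i(w_i\cdot x-b_i)\in[-\rho,0]]$.
\end{definition}

By Cramer's rule, there is $B'=\poly$ such that every halfspace over $\calX$ has a representation with $1\le w\cdot x\le2^{B'}$ on its positive side and $w\cdot x\le0$ on its negative side. We always use such a representation.

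\subsection{Random Matrices and Change of Measure}

\begin{theorem}[\cite{Tro}]\label{thm:tropp}
(a) If $Y_i$ are independent positive semidefinite $n\times n$ matrices with $\|Y_i\|\le b$ and $\|\sum\E Y_i\|\le a$, then $\Pr[\|\sum Y_i\|\ge2a]\le n(e/4)^{a/b}$.

(b) If $T_i$ are symmetric $n\times n$ matrices and $g_i$ are independent standard Gaussians, then $\Pr[\|\sum g_iT_i\|\ge s]\le2n\exp(-s^2/(2\|\sum T_i^2\|))$.
\end{theorem}

We also use the following consequence of Cauchy--Schwarz. If the density of a law $\Pr'$ with respect to a law $\Pr$ has second moment at most $V$, then every event $\mathcal E$ satisfies
\begin{equation}\label{eq:change}
\Pr[\mathcal E]\ge{\Pr}'[\mathcal E]^2/V.
\end{equation}
If $\Pr'$ shifts a sequence of standard Gaussian vectors, possibly adaptively, by vectors whose squared norms sum to at most $s$, then we may take $V=e^s$.

\subsection{Removing Outliers}

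The \emph{leverage} of $x$ with respect to $\Sigma\succeq0$ is $x^\top\Sigma^{-1}x$, or $\infty$ if $x$ is outside the range of $\Sigma$. Leverage with respect to a set $Y$ refers to $\Sigma=\E_{y\sim Y}yy^\top$. To \emph{trim} $Y$ at level $\ell>n$, we proceed in rounds. A round discards all points of $\R^n$ whose leverage with respect to the current $Y$ exceeds $\ell$. Its \emph{weight} is the total leverage of the discarded members of $Y$, divided by $|Y|$. We stop after the first round of weight at most $1/2$.

\begin{lemma}[cf.\ \cite{DV}]\label{lem:trim}
There is $\Delta=\poly$, with $\Delta\ge(nB)^2$, such that the following holds for $Y\subseteq\calX$ with $\log|Y|\le(nB)^2$. In any sequence of trimming rounds, interleaved with arbitrary deletions, the total weight is at most $\Delta$. A round of weight $\tau$ discards at most a $\tau/\ell$ fraction of the current set. After trimming, all surviving points have leverage at most $2\ell$ with respect to the surviving set.
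\end{lemma}

\begin{proof}
The product of the nonzero eigenvalues of the integer matrix $\sum_{y\in Y}yy^\top$ lies between $1$ and $(4^B|Y|)^n$. While the rank stays fixed, deletions do not increase this product, and a round of weight $\tau$ multiplies it by at most $e^{-\tau}$. The rank drops at most $n$ times, and every weight is at most $n$. This proves the first claim. The second is Markov's inequality. For the third, the last round retains at least half of the matrix in the semidefinite order.
\end{proof}

\section{Learning Intersections of Halfspaces}

We fix the parameters
\[
\theta=L^{-70},\qquad\gamma=\theta/8,\qquad\eta=\gamma/200,\qquad R=\sqrt{200\Delta},\qquad t_j=2^j\sqrt n\quad(j\ge0).
\]
Let $J=O(L)$ be the least index with $t_J\ge4R^2$.

\subsection{A Weak Learning Algorithm}

The procedure below looks only at positive examples. Its subroutines are developed in the rest of this section.

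\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Input:} A set $P\subseteq\calX$ with $\log|P|\le(nB)^2$. \qquad\textbf{Output:} A region $D$.

\smallskip
\textsc{FindRegion}$(P)$:
\begin{enumerate}
\item Partition $\R^n$ using Lemma~\ref{lem:stable}, and guess a part $D_0$. With probability $1/2$, or if $D_0$ is not trimmed, return $D_0$.
\item Let $X=P\cap D_0$, and find a base $Z\subseteq X$ using Lemma~\ref{lem:list}.
\item Toss a coin. Obtain a region $D_1$ from Lemma~\ref{lem:far} on heads, and from Lemmas~\ref{lem:enlarge} and~\ref{lem:near} on tails. Return $D_0\cap D_1$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{lemma}\label{lem:key}
\textsc{FindRegion} runs in time $2^{\tO(\sqrt n)}|P|^{O(1)}$. Suppose that $1\le w\cdot x\le2^{B'}$ on $P$, and let $N$ be any distribution on $\{x:w\cdot x\le0\}$. Then with probability $2^{-\tO(\sqrt n)}$,
\[
N(D)\ge(1+\eta)P(D)\qquad\text{and}\qquad N(D)\ge2^{-\tO(\sqrt n)}.
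\]
\end{lemma}

For $K\ge2$, apply the lemma $O(\eta^{-1}\log K)$ times. Each time, condition $P$ and $N$ on the regions found so far, and stop if no point of $P$ remains. With probability $K^{-\tO(\sqrt n)}$, the intersection $D$ of these regions satisfies
\begin{equation}\label{eq:iterate}
N(D)\ge K\cdot P(D)\qquad\text{and}\qquad N(D)\ge K^{-\tO(\sqrt n)}.
\end{equation}
If $\log K=O(nB)$, then $D$ is again a region.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\ge2^{nB}$, then $|\calX|\le k^{O(1)}$ and a lookup table suffices. Otherwise we give a weak learner. We may assume that each label has probability at least $1/3$, since otherwise a constant hypothesis works. Let $\calD_+$ and $\calD_-$ be the two conditional distributions. Some facet is violated with probability at least $1/k$ under $\calD_-$. Let $N$ be $\calD_-$ conditioned on this event.

Draw $P$ from $\calD_+$ and apply \eqref{eq:iterate} with $K=2k$. On success,
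\[
\calD_-(D)-P(D)\ge N(D)/(2k)\ge\beta,\qquad\text{where }\beta=k^{-\tO(\sqrt n)}.
\]
Taking $|P|=(nB/\beta)^{O(1)}$ ensures that $|P(D)-\calD_+(D)|\le\beta/4$ for all regions, and respects $\log|P|\le(nB)^2$. We repeat $k^{\tO(\sqrt n)}$ times and test the outputs on fresh examples. This finds a region with $\calD_-(D)-\calD_+(D)\ge\beta/2$. Either a constant, or the hypothesis that is negative exactly on $D$, then has advantage at least $\beta/8$. Theorem~\ref{thm:boost} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:margin}]
Round each example to a point within distance $\rho/3$ that has $O(\log(n/\rho))$-bit coordinates. The polyhedron with thresholds $b_i-\rho/2$ labels the rounded examples correctly, so Theorem~\ref{thm:main} applies.
\end{proof}

Until the end of Section~\ref{sec:key}, we fix $P$, $w$ and $N$ as in Lemma~\ref{lem:key}.

\subsection{Smooth Partitions and Sparse Sets}

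Let $X\subseteq P$ be a set that has been trimmed at level $100\Delta$. Let $\mu$ be its uniform distribution, and let $\E$ denote expectation under $\mu$. We choose coordinates on the span of $X$ in which $\E xx^\top=I$. Every point that survived the trimming lies in this span and has $\|x\|\le R$. The \emph{density} of $A$ in $C$ is $\mu(A\mid C)$.

\begin{definition}[Smooth set]
Let $C\subseteq X$ have mean $\bar x$ and covariance $\Gamma$, and put $\tilde x=x-\bar x$. We call $C$ \emph{$t$-smooth} if $\Gamma\preceq tI$ and, for all symmetric matrices $F$,
\[
\Var_C(\tilde x^\top F\tilde x)\le t\left(\E_C\|F\tilde x\|^2+\|F\|_{\rm F}^2\right).
\]
\end{definition}

Testing smoothness is an eigenvalue problem, and every set is $4R^2$-smooth.

\begin{lemma}\label{lem:partition}
We can compute partitions $\calP_0,\calP_1,\dots$ of $X$, each refining the next and with $\calP_j=\{X\}$ for $j\ge J$, such that the cells of $\calP_j$ are $t_j$-smooth and $\calP_j$ has entropy $O(nL^3/t_j)$. They arise by repeatedly splitting a cell with a quadratic inequality into two parts of relative mass at least $1/\poly$.
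\end{lemma}

\begin{proof}
Let $\psi(a)=a\ln(4e^2R^2/a)$, so that $\psi'\ge1$ on $(0,4R^2]$, and let $\Psi(\Gamma)=\tr\psi(\Gamma)$. Our potential is the average of $\Psi$ over the covariances of the cells. It is nonnegative and initially $O(nL)$. For $j=J-1,\dots,0$, we split cells until all are $t_j$-smooth.

Suppose $C$ is not $t$-smooth. Then some $\phi$ has $\E_C\phi=0$, $\E_C\phi^2>t$ and $|\phi|\le8R^2$. Here either $\phi=u\cdot\tilde x$ with $\|u\|=1$, or $\phi=\tilde x^\top F\tilde x-\tr F\Gamma$ with $\tr F^2\Gamma+\|F\|_{\rm F}^2=1$. Split the range of $|\phi|$ dyadically, and negate $\phi$ if necessary. This gives $\tau\ge1/2$ such that $H=\{\phi>\tau\}$ has density $\alpha$ in $C$ with $\alpha\tau^2=\Omega(t/L)$. Both $\alpha$ and $1-\alpha$ are at least $1/\poly$, the latter because $\phi$ is bounded and has mean zero. We split $C$ along $H$, which has entropy $O(\alpha L)$.

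Let $\Gamma_1,\Gamma_2$ be the second moments, and $m_1,m_2$ the means, of $\tilde x$ on $H$ and on $C\setminus H$. Since $\psi'\ge1$, we have $\Psi(\Gamma_i-m_im_i^\top)\le\Psi(\Gamma_i)-\|m_i\|^2$. Also
\[
\Psi(\Gamma)-\alpha\Psi(\Gamma_1)-(1-\alpha)\Psi(\Gamma_2)=\alpha\Div(\Gamma_1,\Gamma)+(1-\alpha)\Div(\Gamma_2,\Gamma),
\]
where $\Div(A,A')=\tr(A\ln A-A\ln A'-A+A')$. If $A$ and $A'$ have eigenpairs $(a_i,e_i)$ and $(a'_l,e'_l)$, then
\[
\Div(A,A')=\sum_{i,l}(e_i\cdot e'_l)^2\Big(a_i\ln\frac{a_i}{a'_l}-a_i+a'_l\Big)\ge\sum_{i,l}(e_i\cdot e'_l)^2\frac{(a_i-a'_l)^2}{2(a_i+a'_l)}.
\]
By Cauchy--Schwarz, $(\tr F(A-A'))^2\le2\Div(A,A')\tr F^2(A+A')$. In the quadratic case, take $A=\alpha\Gamma_1\preceq\Gamma$ and $A'=\alpha\Gamma$ to get $\alpha\Div(\Gamma_1,\Gamma)\ge(\alpha\tau)^2/4$. In the linear case, $\alpha\|m_1\|^2\ge\alpha\tau^2$.

In both cases the potential drops by $\mu(C)\cdot\Omega(\alpha t/L)$, while the entropy grows by $\mu(C)\cdot O(\alpha L)$. All splits leading to $\calP_j$ have $t\ge t_j$, and summing over them gives the bound.
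\end{proof}

Write $C_j(x)$ for the cell of $\calP_j$ that contains $x$.

\begin{definition}[Sparse set]
A set $A\subseteq X$ is \emph{$(\vartheta,c)$-sparse} if $\mu(A)\le c/t_0$ and
\[
\sum_{C\in\calP_j}\big(\mu(A\cap C)-\vartheta\mu(C)\big)_+\le c/t_j\qquad\text{for all }j\le J.
\]
The \emph{price} of a point $x\in A$ is
\[
\kappa_A(x)=t_0+\sum_{j<J}t_{j+1}\one[\mu(A\mid C_j(x))>2\vartheta].
\]
\end{definition}

Subsets inherit sparsity, and both parameters add under unions. A set of mass at most $1/t_J$ is $(0,1)$-sparse. Since $t_J\ge(nB)^2$, the numerical conditions of the next lemma hold whenever $\theta\le\vartheta\le L^{-2}$ and $c=\tO(\sqrt n)$.

\begin{lemma}\label{lem:sparse}
Let $A$ be $(\vartheta,c)$-sparse, with $\vartheta\le L^{-2}$ and $c\le\vartheta t_J$.
\begin{enumerate}
\item[(a)] If $t_j\ge\kappa_A(x)$, then $\mu(A\mid C_j(x))\le2\vartheta$. Also $\mu(A)\le2\vartheta$.
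\item[(b)] $\E[\kappa_A\one_A]=O(Lc)$.
\item[(c)] The cells of $\calP_j$ in which $A$ has density above $1/8$ have total mass at most $16c/t_j$.
\item[(d)] For $A'\subseteq A$, at most $O(L)\E[\kappa_A\one_{A'}]$ eigenvalues of $\E[xx^\top\one_{A'}]$ exceed $1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (c) follow from the definitions, with $j=J$ bounding $\mu(A)$. The part of $A$ in cells of $\calP_j$ of density above $2\vartheta$ has mass at most $2c/t_j$, which gives (b).

For (d), write $x^\top Fx=\tilde x^\top F\tilde x+2(F\bar x)\cdot\tilde x+\bar x^\top F\bar x$ in each cell. Smoothness and $\E xx^\top=I$ give $\E\Var(x^\top Fx\mid\calP_j)\le10t_j\|F\|_{\rm F}^2$. By duality, every function $\phi$ satisfies
\[
\big\|\E[(\phi-\E[\phi\mid\calP_j])\,xx^\top]\big\|_{\rm F}^2\le10t_j\E\phi^2.
\]
For $j\le J+1$, let $A_j$ consist of those $x\in A'$ for which $j$ is the least index with $t_j\ge\kappa_A(x)$. By (a), $\E[\one_{A_j}\mid\calP_j]\le2\vartheta$. Hence $\E[xx^\top\one_{A'}]$ is the sum of two matrices. The first has norm at most $2\vartheta(J+2)\le1/200$. The second has squared Frobenius norm at most $10(J+2)\sum_jt_j\mu(A_j)=O(L)\E[\kappa_A\one_{A'}]$.
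\end{proof}

We next arrange for the set where $w\cdot x$ is large to be sparse. Let $\mathrm{lv}(x)=\lceil\log_2(w\cdot x)\rceil$, and call $X$ \emph{stable} if
\[
\sum_{j\le J}t_j\,\mathrm I(\mathrm{lv};\calP_j)\le\sqrt n,
\]
where $\mathrm I$ is mutual information under $\mu$, in nats.

\begin{lemma}\label{lem:stable}
We can randomly partition $\R^n$ into $2^{\tO(\sqrt n)}$ regions so that the following holds with probability $1/2$. At least $0.9$ of $P$ lies in parts $D_0$ that are trimmed, have $P(D_0)\ge2^{-\tO(\sqrt n)}$, and have $P\cap D_0$ stable.
\end{lemma}

\begin{proof}
Let $\tau=\sum_{j\le J}t_j$, and let $m$ be a sufficiently large constant multiple of $L\tau/\sqrt n$. Draw $j_1,\dots,j_m$ independently, each equal to $j$ with probability $t_j/\tau$. Start from $\R^n$. In step $l$, trim each active part at level $100\Delta$ with respect to the points of $P$ in it. Set aside the discarded pieces as inactive parts, and split what remains by its own partition $\calP_{j_l}$. Stop just after the trimming in a uniformly random step.

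Follow a random point of $P$. By Lemma~\ref{lem:trim}, it is discarded with probability at most $0.01$. Since $\mathrm{lv}$ has entropy $O(L)$, the chain rule shows that an average split reveals $O(L/m)$ information about it. As $j_l$ is independent of the current part, the expectation of $\sum_jt_j\mathrm I(\mathrm{lv};\calP_j)$ in the final part, counted as zero if that part is inactive, is $O(L\tau/m)\le\sqrt n/100$. So the final part is active and unstable with probability at most $0.01$.

The splits have total entropy at most $m\sum_j(t_j/\tau)O(nL^3/t_j)=\tO(\sqrt n)$, and trimming loses at most a constant factor of mass. Thus, for a suitable $s=\tO(\sqrt n)$, the final part is active and has mass below $e^{-s}$ with probability at most $0.01$. Markov's inequality over the random choices now gives the claim about $0.9$ of $P$.

Finally, we never subdivide a set of mass below $e^{-s}$, which does not affect the parts just counted. A path then contains at most $m+2\Delta$ trimming rounds and $s\cdot\poly$ binary splits. So there are at most $e^s\poly$ parts, and each is a region.
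\end{proof}

From now on $X$ is stable. Let $\sigma_*\ge1$ be the least power of two for which
\[
O_*=\{x\in X:w\cdot x>\sigma_*\}
\]
has mass $p\le\gamma$. A cell in which $O_*$ has density $a\ge\theta\ge8p$ contributes at least $\mu(C)(a\ln(a/p)-a+p)\ge\mu(C)a$ to $\mathrm I(\one_{O_*};\calP_j)$. This information is at most $\mathrm I(\mathrm{lv};\calP_j)\le\sqrt n/t_j$. Therefore
\begin{equation}\label{eq:osparse}
O_*\text{ is }(\theta,\sqrt n)\text{-sparse}.
\end{equation}

\subsection{Guessing a Nonnegative Linear Function}

We begin by showing how to guess a direction correlated with a nonnegative function.

\begin{lemma}\label{lem:moment}
Let $t=t_j$, $\alpha\ge1/t$ and $K=L^5$. Suppose we are given $A\subseteq X$ and a map $z(x)=Gx+y(x)$ on $A$, with $\E[zz^\top\one_A]\preceq I$, $\|G\|\le2$ and $\|y(x)\|^2\le3t$. We can generate a unit vector $q$ with the following guarantee.

Let $\|v\|^2\le K\alpha$ and $v\cdot z\ge0$ on $A$. Suppose that $v\cdot z\ge1$ on a set $H\subseteq A$ of mass at least $\alpha$. Suppose also that in every cell of $\calP_j$ meeting $H$, the density of $A$ is at least $1/2$ and that of $H$ is at most $2\theta$. Then $q\cdot v\ge\sqrt\alpha/30$ with probability $e^{-\tO(t\alpha)}$.
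\end{lemma}

\begin{proof}
\emph{Sampling cells.} Let $\xi=10^{-6}/K$. Call a cell \emph{usable} if $A$ has density at least $1/2$ in it. A usable cell $C$ is \emph{bad} if the mean of $v\cdot z$ on $A\cap C$ exceeds $\xi$. Bad cells have total mass $p\le2K\alpha/\xi^2$. Since $\alpha\le2\theta$, we have $p\le1/2$. The part of $H$ in bad cells has mass at most $2\theta p\le\alpha/2$.

Draw $m=\lceil tL^2\rceil$ cells independently according to their masses. With probability $e^{-2pm}=e^{-\tO(t\alpha)}$, none is bad. Condition on this event. The draws remain independent, and the probability of each remaining cell grows by a factor between $1$ and $2$. Let $\nu=\frac1m\sum\mu(\cdot\mid C)$, summed over the usable cells drawn. In such a cell, put $\tilde z=z-\E[z\mid A\cap C]$ on $A$, and $\tilde z=0$ elsewhere. Then $\E_C\tilde x\tilde x^\top\preceq tI$ and $\E_C\tilde z\tilde z^\top\preceq14tI$. By Theorem~\ref{thm:tropp}(a) and the scalar Chernoff bound, with probability $0.9$,
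\[
\nu(\tilde x\tilde x^\top)\preceq4I,\qquad\nu(\tilde z\tilde z^\top)\preceq4I,\qquad\nu(H)\ge\alpha/4.
\]

\emph{The third moments are small.} We claim that for every vector $u$ and symmetric $F$,
\begin{equation}\label{eq:tensor}
\nu\big((u\cdot\tilde z)\,\tilde z^\top F\tilde z\big)\le O(\sqrt t)\,\|u\|\,\|F\|_{\rm F}.
\end{equation}
The means of $x$ on $C$ and on $A\cap C$ are within distance $\sqrt{2t}$. So on $A$ we have $\tilde z=G\tilde x+\tilde y$ with $\|\tilde y\|=O(\sqrt t)$, and
\[
\tilde z^\top F\tilde z=\tilde x^\top G^\top FG\tilde x+\tilde y^\top F(\tilde z+G\tilde x).
\]
By smoothness, the first term has average variance $O(t)\|F\|_{\rm F}^2$ within cells. The second has second moment $O(t)\|F\|_{\rm F}^2$ on $A$. The function $u\cdot\tilde z$ vanishes outside $A$, has mean zero in each cell, and has second moment at most $4\|u\|^2$. Cauchy--Schwarz gives \eqref{eq:tensor}.

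\emph{Guessing a moment vector.} Let $T_i=\nu(\tilde z_i\tilde z\tilde z^\top)$. By \eqref{eq:tensor} and the symmetry of the third moment tensor, $\|\sum T_i^2\|=O(t)$. The vector $a=\nu((v\cdot\tilde z)^2\tilde z)$ has norm $O(K\alpha\sqrt t)$ and lies in the known convex set
\[
\mathcal M=\{(\tr T_i\Theta)_i:\Theta\succeq0,\ \tr\Theta\le K\alpha\}.
\]
By Theorem~\ref{thm:tropp}(b), with probability $0.9$ a standard Gaussian $g$ satisfies $\max_{b\in\mathcal M}|g\cdot b|\le\omega$, where $\omega=O(K\alpha\sqrt{tL})$.

Given $a'$ within distance $r$ of $a$, put $s=r^2/(8\omega)$, and let $a''$ be the point of $\mathcal M$ nearest to $a'+sg$. If we had used $a+sg$ instead, then with probability $0.9$ we would have
\[
\|a''-a\|^2\le sg\cdot(a''-a)\le2s\omega=r^2/4.
\]
By \eqref{eq:change}, we get $\|a''-a\|\le r/2$ with probability $0.8e^{-64\omega^2/r^2}$. Start from $0$ and repeat until $r\le r_*=\xi\sqrt{K\alpha}$. The exponents form a geometric series. So with probability $e^{-\tO(t\alpha)}$, we obtain $\hat a$ with $\|\hat a-a\|\le r_*$.

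\emph{Decoding.} Consider the set of all $u$ with $\|u\|^2\le K\alpha$ and $u\cdot\tilde z\ge-\xi$ on the support of $\nu$. It contains $v$, because $v\cdot z\ge0$ and no sampled cell is bad. On this set $\Phi(u)=\frac13\nu((u\cdot\tilde z+\xi)^3)$ is convex. Let $\hat v$ minimize $\Phi(u)-\hat a\cdot u$ there. We have $\|\nabla\Phi(v)-a\|\le8r_*$, and $(b^2-b'^2)(b-b')\ge|b-b'|^3$ for $b,b'\ge0$. By optimality,
\[
\nu(|(\hat v-v)\cdot\tilde z|^3)\le(\nabla\Phi(\hat v)-\nabla\Phi(v))\cdot(\hat v-v)\le(\hat a-\nabla\Phi(v))\cdot(\hat v-v)\le18\xi K\alpha\le\alpha/10^4.
\]
Let $E=\{\hat v\cdot\tilde z\ge1/2\}$. Since $v\cdot\tilde z\ge1-\xi$ on $H$, we get $\nu(H\setminus E)\le\alpha/8$, and so $\nu(E)\ge\alpha/8$. H\"older's inequality then gives $v\cdot\nu(\tilde z\one_E)\ge\nu(E)/4$. Since $\|\nu(\tilde z\one_E)\|\le2\sqrt{\nu(E)}$, we may take $q$ in the direction of $\nu(\tilde z\one_E)$.
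\end{proof}

We will apply this lemma on subsets of $X$ that may be very thin in some directions. For $S\subseteq X$, write $\Sigma_S=\E[xx^\top\one_S]$ and $\|u\|_S^2=u^\top\Sigma_Su$. The \emph{thin space} of $S$ is spanned by the eigenvectors of $\Sigma_S$ with eigenvalue below $1/2$. By Lemma~\ref{lem:sparse}, it has dimension $\tO(\sqrt n)$ whenever $X\setminus S$ is $(2\theta,4\sqrt n)$-sparse. Put $R_1=\sqrt{4\Delta t_J}$ and $Q=3RR_1$.

\begin{definition}[Base]
A set $Z\subseteq X$ is a \emph{base} if $X\setminus Z$ is $(\theta,3\sqrt n)$-sparse and $|u\cdot x|\le R_1\|u\|_Z$ for all $u$ and all $x\in Z$.
\end{definition}

For $x$ in a base $Z$, write $\zeta(x)=\Sigma_Z^{-1/2}x=G_Zx+y_Z(x)$, where $y_Z(x)$ is the component in the thin space and $\|G_Z\|^2\le2$. Put $\lambda=\|y_Z\|^2$, so that $\E[\lambda\one_Z]=\tO(\sqrt n)$. Call a cell of $\calP_j$ \emph{crowded} if more than a quarter of it lies outside $Z$ or has $\lambda>t_j$. No cell is crowded for $j\ge J$. Define the \emph{importance} of $x\in Z$ by
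\[
\iota_Z(x)=1+\lambda(x)+\sum_{j<J}t_{j+1}\one[C_j(x)\text{ is crowded}].
\]
By Lemma~\ref{lem:sparse}(c) and Markov's inequality, the crowded cells of $\calP_j$ have mass $\tO(\sqrt n)/t_j$. Hence
\begin{equation}\label{eq:iota}
\E[\iota_Z\one_Z]=\tO(\sqrt n)\qquad\text{and}\qquad1\le\iota_Z\le\poly.
\end{equation}
Moreover, $\zeta\zeta^\top\preceq2G_Zxx^\top G_Z^\top+2y_Zy_Z^\top$. Apply Lemma~\ref{lem:sparse}(d) to the first term and a trace bound to the second. For $A$ as in that lemma and $A'\subseteq A\cap Z$, we find that
\begin{equation}\label{eq:eigs}
\E[\zeta\zeta^\top\one_{A'}]\text{ has at most }O(L)\,\E[(\kappa_A+\lambda)\one_{A'}]\text{ eigenvalues above }1/2.
\end{equation}

The next lemma upgrades correlation to high accuracy. The cost depends only on the set where the function is not negligible.

\begin{lemma}\label{lem:guess}
Given a base $Z$, a precision $2\le\Lambda\le e^{L^3}$ and a budget $1\le c\le\tO(\sqrt n)$, we can generate a vector $\hat u$ with the following guarantee. Let $u\cdot x\ge0$ on $X$ and $\|u\|_Z\le1$. Suppose that $H=\{x\in Z:u\cdot x>1/\Lambda\}$ lies in a $(\theta,2\sqrt n)$-sparse set $O$, and that
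\[
\E[(\kappa_O+\iota_Z)\one_H]\le c.
\]
Then with probability $e^{-\tO(c)}$, we have $|u\cdot x-\hat u\cdot x|\le Q/\Lambda$ for all $x\in Z$.
\end{lemma}

\begin{proof}
Divide $H$ into $O(L^4)$ \emph{classes}, according to the dyadic range of $u\cdot x$ and the least index $i$ with $t_i\ge\kappa_O(x)+\iota_Z(x)$. Let $K=L^5$.

Starting from $S=Z$, we delete one set $V$ per round until the \emph{energy} $\mathsf e=\|u\|_S^2$ is at most $(R/\Lambda)^2$. We show that each round, with probability $e^{-\tO(c)}$, finds $V$ such that
\begin{equation}\label{eq:round}
\|u\|_V^2\ge\frac{\mathsf e}{8K^4},\qquad V\text{ is }(L^{-26},32K^4c)\text{-sparse},\qquad\E[\lambda\one_V]\le32K^4c.
\end{equation}
There are then at most $L^{24}$ rounds. We guess their number, as well as the indices and powers of two used below. Each of these has $\poly$ possible values.

\emph{The current geometry.} Suppose all rounds so far have succeeded. Then $U=Z\setminus S$ is $(L^{-2},\tO(c))$-sparse, and $\E[\lambda\one_U]=\tO(c)$. By \eqref{eq:eigs}, the matrix $\Sigma'=\E[\zeta\zeta^\top\one_S]$ has only $r=\tO(c)$ eigenvalues below $1/2$ on the range of $\Sigma_Z$. On $S$, let $z=\Sigma'^{-1/2}\zeta$, and let $\lambda'$ be the squared norm of the component of $z$ in these $r$ directions. Then $z=Gx+y$ with $\|G\|\le2$ and $\|y\|^2\le2\lambda+\lambda'$. Also $\E[\lambda'\one_S]\le r$. Define $\iota'$ on $S$ in the same way as $\iota_Z$, with $U$ and $\lambda'$ in place of $X\setminus Z$ and $\lambda$, and without the initial $1$. As in \eqref{eq:iota}, $\E[\iota'\one_S]=\tO(c)$.

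\emph{A correlated direction.} Restrict all classes to $S$. Points outside $H$ carry energy at most $\Lambda^{-2}\le\mathsf e/R^2$. So some class $H_1$, with values in $(m,2m]$ say, carries energy $\Omega(\mathsf e/L^4)$. Let $\alpha$ be the power of two in $(\mu(H_1)/4,\mu(H_1)/2]$. By Markov's inequality, there is $j$ with $1\le t_j\alpha\le\tO(c)$ such that
\[
H_1'=\{x\in H_1:\kappa_O(x)+\iota_Z(x)+\iota'(x)\le t_j\}
\]
has mass at least $\alpha$. Let $A=\{x\in S:\lambda(x),\lambda'(x)\le t_j\}$. In each cell of $\calP_j$ meeting $H_1'$, the density of $A$ is at least $1/2$ and that of $O$ is at most $2\theta$. On $S$ we can write $u\cdot x/m=v\cdot z$ with $\|v\|^2=\mathsf e/m^2\le K\alpha$. Lemma~\ref{lem:moment} therefore gives, with probability $e^{-\tO(c)}$, a function $\phi=q\cdot z$ with
\[
\E[\phi^2\one_S]\le1\qquad\text{and}\qquad\E[\phi\,(u\cdot x)\one_S]\ge\frac{\sqrt{\mathsf e}}{30\sqrt K}.
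\]

\emph{The deleted set.} Points outside $H$ contribute at most $1/\Lambda\le\sqrt{\mathsf e}/R$ to the last expectation. So some class $H_2$, of mass $\alpha_2$ and index $i$, satisfies $\E[\phi_+\,(u\cdot x)\one_{H_2}]\ge\sqrt{\mathsf e}/K^2$. Let $\tau$ be the largest power of two not exceeding $1/(2K^2\sqrt{\alpha_2})$, and put
\[
V_0=\{x\in S:\phi(x)\ge\tau,\ \iota_Z(x)\le t_i\}.
\]
Then $\mu(V_0)\le16K^4\alpha_2$. The points of $H_2\setminus V_0$ contribute at most $\tau\sqrt{\alpha_2\mathsf e}\le\sqrt{\mathsf e}/(2K^2)$ to $\E[\phi_+\,(u\cdot x)\one_{H_2}]$. By Cauchy--Schwarz, $H_2\cap V_0$ carries energy at least $\mathsf e/(4K^4)$.

Let $V$ be the part of $V_0$ in those cells of $\calP_i$ where $V_0$ has density at most $L^{-26}$. The other cells have mass at most $16K^4L^{26}\alpha_2$, and $H_2$ has density at most $2\theta$ in each of them. So the energy of $H_2$ in them is at most $128\theta K^4L^{26}\mathsf e\le\mathsf e/(8K^4)$. This proves the first part of \eqref{eq:round}. The other two follow because the partitions are nested and $t_i\mu(V)\le16K^4t_i\alpha_2\le32K^4c$.

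\emph{Finishing.} The vector $\Sigma_Z^{1/2}u$ has norm at most $1$. After the last round, it is within $\sqrt2R/\Lambda$ of the known $r$-dimensional eigenspace of $\Sigma'$ described above. A uniform point of the ball of radius $2$ in that space is within $3R/\Lambda$ of it with probability $(2\Lambda)^{-r}=e^{-\tO(c)}$. This gives $\|u-\hat u\|_Z\le3R/\Lambda$, and the pointwise bound follows because $Z$ is a base.
\end{proof}

\subsection{A Short List for All Scales}

Call $u$ \emph{admissible} if $u\cdot x\ge0$ on $X$ and $O_u=\{x\in X:u\cdot x>1\}$ is $(\theta,2\sqrt n)$-sparse. Write $\kappa_u=\kappa_{O_u}$. Let $Z_u$ be the result of trimming $X\setminus O_u$ at level $\Delta t_J$. By Lemma~\ref{lem:trim}, this discards mass at most $1/t_J$, and $Z_u$ is a base. The following lemma is what allows us to prune the list.

\begin{lemma}\label{lem:cover}
There is $\Lambda_0=e^{O(L^2)}$ with the following property. Every finite nonempty set $\calW$ of admissible vectors contains a vector $u'$ such that $\|u\|_{Z_{u'}}\le\Lambda_0$ for a $2^{-\tO(\sqrt n)}$ fraction of $u\in\calW$.
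\end{lemma}

\begin{proof}
Put $Q_1=16Q$ and $\Lambda_0=Q_1^{\lceil4L\rceil+1}$.

\emph{Clusters.} Fix a base $Z$, and consider $u\in\calW$ with $\|u\|_Z>\Lambda_0$. Let $\bar u=u/\|u\|_Z$. For $1\le i\le\lceil4L\rceil+1$, put
\[
H_i=\{x\in Z:\bar u\cdot x>Q_1^{-i}\}\subseteq O_u,\qquad c_i=\E[(\kappa_u+\iota_Z)\one_{H_i}].
\]
Since $\|\bar u\|_{H_1}^2>1/2$, \eqref{eq:eigs} gives $c_1=\Omega(1/L)$. All $c_i$ are $\tO(\sqrt n)$, so $c_{i+1}\le2c_i$ for some $i$. Set $H(u)=H_i$, and let the \emph{cost} $c$ be the least power of two that is at least $\max\{1,c_{i+1}\}$. Then
\begin{equation}\label{eq:cost}
\E[(\kappa_u+\iota_Z)\one_{H(u)}]=\Omega(c/L).
\end{equation}
Run Lemma~\ref{lem:guess} with precision $Q_1^{i+1}$ and budget $c$. With probability $e^{-\tO(c)}$, its output is within $Q_1^{-i}/16$ of $\bar u$ in the supremum norm on $Z$. So among the normalized vectors with the same $(i,c)$, at most $e^{\tO(c)}$ can be pairwise more than $Q_1^{-i}/8$ apart. We can therefore group them into $e^{\tO(c)}$ \emph{clusters} of diameter at most $Q_1^{-i}/4$. By the choice of $\Lambda_0$,
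\begin{equation}\label{eq:cluster}
\text{every member of the cluster of $u$ exceeds $1$ on all of $H(u)$.}
\end{equation}

\emph{Excluding heavy clusters.} Call a cluster \emph{heavy} if some member $u$ has $\E[\iota_Z\one_{H(u)}]\ge\E[\kappa_u\one_{H(u)}]$, and fix one such member. Call a tuple of points of $Z$ \emph{good for $Z$} if it meets $H(u)$ for the fixed member of every heavy cluster.

Draw $m$ points of $Z$ with probabilities proportional to $\iota_Z$. By \eqref{eq:iota} and \eqref{eq:cost}, they miss the set chosen for a heavy cluster of cost $c$ with probability at most $\exp(-cm/\tO(\sqrt n))$. For a large enough $m=\tO(\sqrt n)$, a union bound over all costs and clusters shows that the tuple is good with probability $1/2$. Since $1\le\iota_Z\le\poly$, a tuple drawn from $\mu^m$ is good with probability $2^{-\tO(\sqrt n)}$.

By averaging, one tuple is good for $Z_u$ for every $u$ in a subset $\calW_0$ containing a $2^{-\tO(\sqrt n)}$ fraction of $\calW$. All members of $\calW_0$ are at most $1$ on this tuple. By \eqref{eq:cluster}, no member of $\calW_0$ belongs to a heavy cluster over $Z_{u'}$ for any $u'\in\calW_0$.

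\emph{Charging.} Given $\calW_r$, choose any $u_r\in\calW_r$. If half of $\calW_r$ has norm at most $\Lambda_0$ on $Z_{u_r}$, stop. Otherwise some cluster over $Z_{u_r}$, of cost $c^{(r)}$ say, contains an $e^{-\tO(c^{(r)})}$ fraction of $\calW_r$. Let $\calW_{r+1}$ be its intersection with $\calW_r$.

Suppose $u$ survives the first $s$ steps, and let $H^{(r)}\subseteq O_u$ be its set $H(u)$ in step $r$. For $r'>r$, the vector $u_{r'}$ lies in the cluster chosen in step $r$. By \eqref{eq:cluster}, $Z_{u_{r'}}$ is disjoint from $H^{(r)}$. So the sets $H^{(r)}$ are pairwise disjoint. None of the chosen clusters is heavy, and \eqref{eq:cost} gives
\[
\sum_{r<s}c^{(r)}\le O(L)\sum_{r<s}\E[\kappa_u\one_{H^{(r)}}]\le O(L)\,\E[\kappa_u\one_{O_u}]=\tO(\sqrt n).
\]
Since every cost is at least $1$, the process stops. When it does, a $2^{-\tO(\sqrt n)}$ fraction of $\calW$ remains.
\end{proof}

To keep the sparsity parameters from growing with each scale, we need a way to restore deleted points on which $w$ is small.

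\begin{lemma}\label{lem:enlarge}
Suppose that $X\setminus S$ is $(2\theta,4\sqrt n)$-sparse and $\|w\|_S\le\sigma$. Given $S$, with probability $2^{-\tO(\sqrt n)}$ we can find $Y\subseteq X$ such that $w\cdot x\le5nR\sigma$ on $Y$ and $\mu(\{w\cdot x\le\sigma\}\setminus Y)\le1/t_J$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto the thin space of $S$, of dimension $d=\tO(\sqrt n)$. Draw $m=\lceil2nt_J\rceil$ points from $\mu$. Among those with $w\cdot x\le\sigma$, fix points $a_1,a_2,\dots$ whose projections form a basis of maximum volume for the span of all their projections. We guess these points correctly with probability $(m+1)^{-d}$. Let
\[
Y=\Big\{x\in X:\pi x=\sum_ic_i\pi a_i\text{ for some }c_i\in[-1,1]\Big\}.
\]
For $x\in Y$, the vector $x-\sum c_ia_i$ is orthogonal to the thin space and has norm at most $(d+1)R$. Hence $w\cdot x\le d\sigma+\sqrt2(d+1)R\sigma\le5nR\sigma$.

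A fresh point with $w\cdot x\le\sigma$ that is not in $Y$ belongs, by Cramer's rule, to every maximum-volume basis for the enlarged sample. By exchangeability, this has probability at most $d/(m+1)\le1/(2t_J)$. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:list}
Let $\Lambda_1=60n^2RQ\Lambda_0$. In time $2^{\tO(\sqrt n)}|X|^{O(1)}$, and with probability $2^{-\tO(\sqrt n)}$, we can find a base $Z$ with $\|w\|_Z\le\Lambda_1\sigma_*$.
\end{lemma}

\begin{proof}
We maintain a list of bases, initially $\{X\}$, and update it $B'$ times as follows.
\begin{enumerate}
\item For each listed $Z$, repeat the following $2^{\tO(\sqrt n)}$ times. Run Lemma~\ref{lem:guess} with precision $\Lambda_1$ and a budget $\tO(\sqrt n)$ that bounds $\E[\kappa_{O_*}\one_{O_*}]+\E[\iota_Z\one_Z]$. Apply Lemma~\ref{lem:enlarge} to $S=\{x\in Z:\hat u\cdot x\le2Q/\Lambda_1\}$. Keep the resulting $Y$ if $X\setminus Y$ is $(\theta,2\sqrt n)$-sparse.
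\item For each kept $Y$, consider the polytope of all $v$ with $0\le v\cdot x\le2^{B'}$ on $X$ and $v\cdot x\le1$ on $Y$. Using polynomially many linear programs, find members $v_1,\dots,v_n$ such that every member is a combination of them with coefficients in $[-2,2]$. This is an approximate barycentric spanner \cite{AK}. Their average $u$ is admissible, and every member $v$ satisfies $v\cdot x\le2n\,u\cdot x$ on $X$.
\item Let $\calW$ be the set of these averages. Greedily choose bases $Z_{u'}$ with $u'\in\calW$ until each $u\in\calW$ has norm at most $\Lambda_0$ on one of them. These form the new list.
\end{enumerate}
By Lemma~\ref{lem:cover}, the new list has size at most $2^{\tO(\sqrt n)}(1+\log|\calW|)$. By induction, all lists have size $2^{\tO(\sqrt n)}$.

Suppose that a listed $Z$ has $\sigma=\|w\|_Z>\Lambda_1\sigma_*$. By \eqref{eq:osparse}, Lemma~\ref{lem:guess} applies to $w/\sigma$ with $O=O_*$. When it succeeds, $S\supseteq Z\setminus O_*$, and $w\cdot x\le\sigma':=3Q\sigma/\Lambda_1$ on $S$. Note that $\sigma'\ge\sigma_*$. So when Lemma~\ref{lem:enlarge} also succeeds, $Y$ is kept, and $w/(5nR\sigma')$ belongs to its polytope. Some base $Z'$ in the new list then has
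\[
\|w\|_{Z'}\le10n^2R\sigma'\Lambda_0=\sigma/2.
\]
We repeat step 1 often enough that an update fails with probability at most $1/(2B')$. Since $\|w\|_X\le2^{B'}$, with probability $1/2$ one of the lists contains a suitable base. We guess which one it is.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Let $\Lambda_2=8R\Lambda_1$. There are two cases, depending on whether many positives lie far above $\sigma_*$ or close to it. In the next two lemmas, $N'$ is any distribution on points of the span of $X$ with $\|x\|\le R$ and $w\cdot x\le0$.

\begin{lemma}\label{lem:far}
Suppose that $\mu(w\cdot x>\Lambda_2\sigma_*)\ge\gamma/2$. Given a base $Z$ with $\|w\|_Z\le\Lambda_1\sigma_*$, with probability $2^{-\tO(\sqrt n)}$ we can find a region $D_1$ with $N'(D_1)=1$ and $\mu(D_1)\le1-\gamma/4$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto the thin space of $Z$, of dimension $d=\tO(\sqrt n)$. For $\|x\|\le R$ we have $|(w-\pi w)\cdot x|\le\Lambda_2\sigma_*/4$. Put $a=2\pi w/(\Lambda_2\sigma_*)$. The halfspace $H=\{a\cdot x\ge1\}$ then has $\mu(H)\ge\gamma/2$ and $N'(H)=0$.

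Draw $m=\poly$ points from $\mu$. Halfspaces with normals in the thin space cut out $m^{O(d)}$ subsets of this sample, which can be enumerated by linear programming. Guess the subset $E$ cut out by $H$. In orthonormal coordinates on the thin space, $a$ belongs to the polytope
\[
\{b:\|b\|_\infty\le2^{B'},\ b\cdot x\ge1\text{ for all }x\in E\}.
\]
Take its lexicographically first vertex. Unless this vertex is $a$, follow the ray from it through $a$ until the ray exits through a proper face, and recurse in that face with the exit point. This expresses $a$ as a convex combination of vertices $b_0,\dots,b_l$ with $l\le d$. Each face is determined by at most $d$ tight constraints, and the faces are nested, so a single ordered list of at most $d$ constraints and the dimensions of the faces determine all the vertices. We guess them with probability $m^{-O(d)}$.

The set $H'=\{x:b_i\cdot x\ge1\text{ for all }i\}$ satisfies $E\subseteq H'\subseteq H$. So the region $H\setminus H'$ misses the sample, and Theorem~\ref{thm:vc} gives $\mu(H\setminus H')\le\gamma/4$. Let $D_1$ be the complement of $H'$.
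\end{proof}

\begin{lemma}\label{lem:near}
Let $\Lambda=e^{O(L^2)}$ be a power of two. Suppose we are given $Y\subseteq X$ with $w\cdot x\le\Lambda\sigma_*$ on $Y$ and $\mu(Y\cap\{w\cdot x>\sigma_*/2\})\ge\gamma/4$. Then with probability $2^{-\tO(\sqrt n)}$ we can find a region $D_1$ with
\[
N'(D_1)-(1+\gamma/16)\mu(D_1)\ge2^{-\tO(\sqrt n)}.
\]
\end{lemma}

\begin{proof}
Put $r=\log_2\Lambda+2$, $\xi=\gamma/(200r)$, $V=\exp(r\sqrt n/\xi)$ and $V'=100V/\gamma$. Start from $W_0=1$ and $A_0=\R^n$. For $i=0,\dots,r-1$, let $\Sigma_i$ be the second moment matrix of the probability measure proportional to $W_i\one_{Y\cap A_i}\,\mu$. Let $A_{i+1}$ consist of the points of $A_i$ with leverage at most $n/\xi$ with respect to $\Sigma_i$. Draw a standard Gaussian $g_i$, and set
\[
z_i(x)=n^{-1/4}\Sigma_i^{-1/2}x\,\one_{A_{i+1}}(x),\qquad W_{i+1}(x)=W_i(x)\exp\big(g_i\cdot z_i(x)-\|z_i(x)\|^2/2\big).
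\]
Output $D_1=\{W_r\ge U\}$, where $U$ is uniform in $[0,V']$. This is a region, since $\ln W_r$ is piecewise quadratic.

For the analysis, shift the mean of $g_i$ to
\[
b_i=-\beta_in^{1/4}\Sigma_i^{1/2}w,\qquad\beta_i=2^i/(\Lambda\sigma_*).
\]
We stop shifting from the first step at which $\beta_i^2w^\top\Sigma_iw>1/\xi$. Thus $\|b_i\|^2$ and $\|z_i\|^2$ are at most $\sqrt n/\xi$. Write $\E'$ for expectation under the shifted law.

Call $x$ \emph{live at $i$} if $x\in A_i$ and all earlier steps were shifted. If $x$ is live at $i+1$, then step $i$ multiplies its weight by $e^{-\beta_iw\cdot x}$ in conditional expectation. Otherwise it multiplies it by $1$. Hence
\begin{equation}\label{eq:live}
\E'\big[W_i(x)\one[x\text{ is live at }i]\big]\le e^{-(\beta_0+\dots+\beta_{i-1})w\cdot x}.
\end{equation}
Consider the expected $\mu$-weight of the points of $Y$ that cease to be live in step $i$. The leverage test accounts for at most $\xi$, by Markov's inequality. By \eqref{eq:live}, the stopping rule accounts for at most
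\[
\xi\max_{x\in Y}\beta_i^2(w\cdot x)^2e^{-(\beta_0+\dots+\beta_{i-1})w\cdot x}\le3\xi.
\]
Points of $X\setminus Y$ have expected final weight at most $1$. Since $\sum_i\beta_i\ge2/\sigma_*$, we conclude that
\[
\E'\mu(W_r)\le1-(1-e^{-1})\gamma/4+4r\xi\le1-\gamma/8.
\]

If $w\cdot x\le0$, then $W_r(x)\ge W'=\prod_i\exp((g_i-b_i)\cdot z_i-\|z_i\|^2/2)$. Here $\E'W'=1$ and $\E'W'^2\le V$, so $\E'\min\{W_r(x),V'\}\ge1-\gamma/100$. Therefore
\[
\E'\big[N'(D_1)-(1+\gamma/16)\mu(D_1)\big]\ge\gamma/(20V').
\]
The quantity in brackets is at most $1$, so it is at least $\gamma/(40V')$ with shifted probability $\gamma/(40V')$. Now apply \eqref{eq:change}, noting that $V'=2^{\tO(\sqrt n)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
The time bound follows from the descriptions of the subroutines. Suppose that the conclusion of Lemma~\ref{lem:stable} holds, and let $m=2^{\tO(\sqrt n)}$ bound the number of parts. If some part has $N(D_0)\ge(1+\eta)P(D_0)$ and $N(D_0)\ge\eta/m$, then step 1 returns it with probability $1/(2m)$.

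Otherwise $\sum(N(D_0)-P(D_0))_+\le2\eta$, and so $\sum(P(D_0)-N(D_0))_+\le2\eta$ as well. The parts with $N(D_0)<(1-8\eta)P(D_0)$ then have $P$-mass at most $1/4$. Hence some trimmed stable part has
\[
N(D_0)\ge(1-8\eta)P(D_0)\ge2^{-\tO(\sqrt n)}.
\]
Suppose that we guess this part and that Lemma~\ref{lem:list} succeeds. Let $N'=N(\cdot\mid D_0)$.

If $\mu(w\cdot x>\Lambda_2\sigma_*)\ge\gamma/2$, then Lemma~\ref{lem:far} applies. If not, the minimality of $\sigma_*$ gives $\mu(\sigma_*/2<w\cdot x\le\Lambda_2\sigma_*)\ge\gamma/2$. Then Lemma~\ref{lem:enlarge}, with $S=Z$ and $\sigma=\Lambda_2\sigma_*$, supplies the set $Y$ required by Lemma~\ref{lem:near}.

In either case, with probability $2^{-\tO(\sqrt n)}$ we have $N'(D_1)\ge(1+\gamma/16)\mu(D_1)$ and $N'(D_1)\ge2^{-\tO(\sqrt n)}$. Since $(1-8\eta)(1+\gamma/16)\ge1+\eta$, the region $D_0\cap D_1$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:soft}}

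\begin{proof}
Round the examples as in Corollary~\ref{cor:margin}. The polyhedron with thresholds $b_i-\rho/2$ contains all rounded positives. It excludes all rounded negatives except a set of probability at most $s$. Call the excluded negatives \emph{far}. If $k/\eps\ge2^{nB}$, a table of majority labels suffices, so assume otherwise.

Draw a sample, and let $P$ be its positives. We cover its negatives greedily by regions. Suppose the uncovered far negatives make up at least $\eps/4$ of the sample. Then those violating some one facet make up at least $\eps/(4k)$. Let $N$ be uniform on them, and apply \eqref{eq:iterate} with $K=32k/\eps^2$. After $(k/\eps)^{\tO(\sqrt n)}$ trials, with high probability we find a region with two properties. Its uncovered negatives form a fraction $a\ge(k/\eps)^{-\tO(\sqrt n)}$ of the sample, and its positives form a fraction at most $\eps a/8$.

Both properties can be checked. We add any region that has them to the cover, and stop when the trials produce none. The hypothesis is negative exactly on the union of the chosen regions. On the sample, it errs on positives of total mass at most $\eps/8$, and on far negatives of total mass at most $\eps/4$. There are at most $(k/\eps)^{\tO(\sqrt n)}$ regions in the cover. By Theorem~\ref{thm:vc}, a sample of size $(k/\eps)^{\tO(\sqrt n)}$ gives error at most $s+\eps/2$ with constant probability. Repeating and validating on fresh examples raises the confidence to $1-\delta$.
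\end{proof}

\appendix
\section{SQ Lower Bounds in All Three Parameters}

We use the following standard criterion.

\begin{theorem}[\cite{BFJ}]\label{thm:sqdim}
If a class contains $d$ functions into $\{\pm1\}$ that are pairwise orthogonal under a distribution, then any SQ algorithm that learns it to error $1/3$ under that distribution makes $\Omega(d^{1/3})$ queries or a query of tolerance $O(d^{-1/3})$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Let $q$ be the largest power of two that is at most $m^{1/10}/2$, and put
\[
b=\min\{\lfloor\log k/\log m\rfloor,\lfloor n/8\rfloor\},\qquad r=\lfloor\sqrt{n/(2b)}\rfloor\ge2.
\]
The hypotheses give $\log q=\Omega(\log m)$ and $b=\Omega(\log k/\log m)$. Let $g(a)=1$ if $a\bmod q<q/2$, and $g(a)=-1$ otherwise. Draw $u$ uniformly from $\{0,\dots,q-1\}^{rb}$. For each $y$ in the same set with $y_1=1$, define $f_y(u)=g(y\cdot u)$.

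\emph{Orthogonality.} Let $y\ne y'$. Modulo $q$, the value $y\cdot u$ is uniform and independent of $(y'-y)\cdot u$, because the latter does not involve $u_1$. The latter is uniform on a nontrivial subgroup of $\mathbb Z_q$, which must contain $q/2$. Since $g(a+q/2)=-g(a)$, we get $\E f_yf_{y'}=0$. The number of these functions is
\[
q^{rb-1}=2^{\Omega(\sqrt{nb}\log m)}=2^{\Omega(\sqrt{n\log k\log m})}.
\]

\emph{Representation.} Split $u$ and $y$ into $b$ blocks $u^{(i)},y^{(i)}$ of length $r$. Let $x$ list the entries of $u^{(i)}$ and $u^{(i)}\otimes u^{(i)}$ for all $i$. This takes at most $2br^2\le n$ coordinates, and we pad with zeros. For every $\tau\in\{0,\dots,rq^2-1\}^b$ with $g(\sum_i\tau_i)=-1$, consider the inequality
\[
\sum_{i=1}^b\big(y^{(i)}\cdot u^{(i)}-\tau_i\big)^2>\tfrac12.
\]
It is affine in $x$, and it fails exactly when $y^{(i)}\cdot u^{(i)}=\tau_i$ for all $i$. So $f_y$ is the intersection of these halfspaces, of which there are at most $(rq^2)^b\le m^b\le k$.

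\emph{Margin.} Each normal vector has norm at most $2rq^3\sqrt n$, and $\|x\|\le q^2\sqrt n$. Each negative point violates some inequality by $1/2$. After scaling the points into the unit ball, the margin is at least $1/(4n^2q^5)\ge1/m\ge\rho$. Theorem~\ref{thm:sqdim} completes the proof.
\end{proof}

\end{document}
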